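\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\vol}{\mathrm{Vol}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\ric}{\mathrm{Ric}}
\newcommand{\rem}{\mathrm{Rm}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\dv}{\mathrm{div}}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\rr}{r_{\rem}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{remark}[theorem]{Remark}

\title{Ricci curvature and convergence of a K\"ahler-Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that along every K\"ahler-Ricci flow on a Fano manifold the Ricci curvature is uniformly bounded in $L^p$ for all $p<\infty$, and that the singular set of a limit has finite Minkowski content in codimension $4$. If the manifold is K-semistable, we prove that the Ricci curvature is uniformly bounded, and that $\ric-g$ tends to zero uniformly at the rate $t^{-1+o(1)}$. The limit is allowed to be singular.
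\end{abstract}

\section{Introduction}

Let $M$ be a Fano manifold of complex dimension $n\ge2$, with a K\"ahler metric $g(0)$ in the class $2\pi c_1(M)$. By a theorem of Cao \cite{cao}, the flow
\begin{equation}\label{flow}
(g_{i\bar j})_t=g_{i\bar j}-R_{i\bar j}=\partial_i\bar\partial_j u
\end{equation}
exists for all $t\ge0$. Sesum \cite{sesum} showed that if $|\ric|\le C$ along (\ref{flow}), then every sequence $t_i\to\infty$ has a subsequence for which $(M,g(t_i+t))$ converges to a limit $(Y,\bar g(t))$, smoothly outside a set $S$ of codimension at least $4$. How much of this hypothesis holds automatically? How large can $S$ be?

Tian and Zhang \cite{tz} weakened the hypothesis to a uniform $L^p$ bound on $\ric$ for some $p>n$. They proved such a bound for $p=4$, which settled the Hamilton-Tian conjecture for $n\le3$. Chen and Wang \cite{cw} and Bamler \cite{b1} then proved the conjecture in all dimensions without establishing that bound. Let $\rr(x,t)$ be the supremum of all $r\le1$ such that $|\rem|(\cdot,t)<r^{-2}$ on $B_{g(t)}(x,r)$. The estimates in \cite{cw,b1} are
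$$|\ric|\le C\rr^{-1},\qquad \vol\{\rr<r\}\le C_\epsilon r^{4-\epsilon},$$
and they control $\ric$ in $L^p$ only for $p<4$. To our knowledge no exponent above $4$ was known in general.

In section 3 we obtain every finite exponent. Throughout the paper, $C$ and $c$ are positive constants depending only on $(M,g(0))$.

\begin{theorem}\label{thm-ricci}
Along every flow (\ref{flow}),
\begin{equation}\label{pointwise}
|\ric|(x,t)\le C\exp\Big(C\sqrt{\log(1/\rr(x,t))}\Big).
\end{equation}
Moreover, for all $t\ge0$ and $1\le p<\infty$,
$$\|\ric\|_{L^p(M,g(t))}\le e^{Cp},\qquad \sup_M|\nabla R|(\cdot,t)\le C,\qquad \sup_M|\ric|(\cdot,t)\le e^{C\sqrt{1+t}}.$$
\end{theorem}

Thus the hypothesis of Tian and Zhang always holds. In section 4 we remove the $\epsilon$ from the volume estimate. This was known for $n=2$ \cite{bz}, and for manifolds with bounded Ricci curvature \cite{jn}. See \cite{hz} for related $L^2$ curvature bounds in real dimension at most $7$.

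\begin{theorem}\label{thm-size}
Along every flow (\ref{flow}), $\vol_{g(t)}\{\rr(\cdot,t)<r\}\le Cr^4$ for all $t\ge0$ and $r>0$. If $(Y,\bar g)$ is a limit of $(M,g(t_i))$ with singular set $S$, then the $r$-neighbourhood of $S$ has volume at most $Cr^4$, and $\ric(\bar g)\in L^p$ for all $p<\infty$.
\end{theorem}

In section 5 we show that Sesum's hypothesis itself holds on every K-semistable manifold.

\begin{theorem}\label{thm-semistable}
If $M$ is K-semistable, then along every flow (\ref{flow}) and for all $t\ge2$,
$$\sup_M|\ric-g|(\cdot,t)\le\frac Ct\exp\big(C\sqrt{\log t}\big),\qquad \sup_M|\rem|(\cdot,t)\le t^C.$$
\end{theorem}

When the limit is smooth, polynomial convergence is due to Sun and Wang \cite{sw}, and finer asymptotics are in \cite{asym}. The new case is that of a singular limit, where the full curvature is unbounded. The exponent $1$ cannot be raised unless $M$ is K\"ahler-Einstein, because $\int_0^\infty\sup_M|\ric-g|\,dt<\infty$ forces convergence to a K\"ahler-Einstein metric on $M$ \cite{pssw}. The proof of Theorem \ref{thm-semistable} uses the recent H\"older estimate of Guo, Ko\l odziej, Song and Sturm \cite{gkss}. The other two theorems do not.

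We do not know whether $\ric$ is uniformly bounded when $M$ is K-unstable. Theorem \ref{thm-ricci} is the best we can prove in that case; see Remark \ref{rem-open}.

\section{Background and notation}

Put $m=2n$, $dd^c=\sqrt{-1}\partial\bar\partial$, and let $\Delta$ be the Riemannian Laplacian. Write $\omega=\omega(t)$ for the K\"ahler form, $\omega_0=\omega(0)$ and $V=\int_M\omega^n$. We normalize $u$ by $\int_Me^{-u}\omega^n=V$, and we set $\varphi(t)=\int_0^tu$, so that $\omega=\omega_0+dd^c\varphi$.

\begin{theorem}[Perelman, Ye, Q. Zhang \cite{st,ye,z1,z2}]\label{thm-perelman}
Along (\ref{flow}), the quantities $|u|$, $|\nabla u|$, $|R|$, the diameter and the Sobolev constant are uniformly bounded, and $cr^m\le\vol\, B(x,r)\le Cr^m$ for $r\le1$.
\end{theorem}

Our estimates are trivial on bounded time intervals. For $t_0\ge2$ consider
\begin{equation}\label{h}
h(s)=(1-2s)\,g\big(t_0-\log(1-2s)\big),\qquad s\in[-2,0].
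\end{equation}
This solves $\partial_sh=-2\ric$ and has $|R|\le C$. By Perelman's monotonicity \cite{p}, $\mu(h(s),\tau)\ge-C$ for $0<\tau\le4$. Since $\partial_tu-\frac12\Delta u-u$ is a function of $t$ alone, the function
\begin{equation}\label{v}
v(s)=(1-2s)\,u\big(t_0-\log(1-2s)\big)
\end{equation}
solves $\partial_sv=\Delta_hv$ up to a function of $s$. Let $K(x,s;y,s')$ be the heat kernel of $h$.

\begin{theorem}[Bamler, Q. Zhang \cite{bz}]\label{thm-bz}
\begin{enumerate}
\item For $0<\tau\le1$ and $d=\dist_{h(-\tau)}(x,y)$,
$$K(x,0;y,-\tau)\ge c\tau^{-m/2}e^{-Cd^2/\tau},\qquad |\nabla_xK|(x,0;y,-\tau)\le C\tau^{-(m+1)/2}e^{-cd^2/\tau}.$$
\item There is $\epsilon_0\in(0,\frac12)$ such that, for $t\ge2$ and $r=\epsilon_0\rr(x,t)$, we have $|\rem|\le r^{-2}$ on $B_{g(t)}(x,r)\times[t-2r^2,t]$.
\end{enumerate}
\end{theorem}

Now let $h(s)$, $s\in[-1,0]$, be any Ricci flow on a closed $m$-manifold. Fix a point $x$, and put $\tau=-s$ and
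$$d\nu_\tau=K(x,0;\cdot,-\tau)\,dV=(4\pi\tau)^{-m/2}e^{-f}dV,\qquad \mathcal T=\ric+\nabla^2f-\frac h{2\tau}.$$
Let $\eta(\tau)=\|\mathcal T\|_{L^2(\nu_\tau)}$. Perelman's entropy formula, together with the inequality $\mathcal W(h,f,\tau)\le0$ for the heat kernel \cite{p}, gives
\begin{equation}\label{entropy}
\int_0^12\tau\,\eta(\tau)^2d\tau\le A:=-\mu(h(-1),1).
\end{equation}
The logarithmic Sobolev inequality of Hein and Naber \cite{hn} has the following consequence \cite[Theorem 12.1]{b3}.

\begin{theorem}[Hein, Naber; Bamler]\label{thm-hyper}
If $w\ge0$ and $\partial_sw\le\Delta w$, then
$\|w(-\tau/3)\|_{L^2(\nu_{\tau/3})}\le\|w(-\tau)\|_{L^{4/3}(\nu_\tau)}$.
\end{theorem}

Finally, we recall what is known about limits of (\ref{flow}).

\begin{theorem}[Bamler \cite{b1,b2}; Chen, Wang \cite{cw}]\label{thm-compact}
We have $\vol\{\rr<r\}\le Cr^3$ at all times. If $t_i\ge2$ and $0<\rho_i\le1$, then a subsequence of $(M,\rho_i^{-2}g(t_i),x_i)$ converges in the pointed Gromov-Hausdorff topology to a space $X$ with the following properties.
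\begin{enumerate}
\item The set $S$ of points with no Euclidean tangent cone is closed and has Hausdorff dimension at most $m-4$. The space $X$ is the completion of the connected K\"ahler manifold $X\setminus S$.
\item The convergence is smooth on $X\setminus S$, and the rescaled curvature radius tends to $0$ along points converging to $S$.
\item If $\rho_i\to0$, all tangent cones are metric cones. The points at which no tangent cone splits off $\R^{m-4}$ form a set of Hausdorff dimension at most $m-5$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Chen, Wang \cite{cw}; see also \cite{tz,csw}]\label{thm-alg}
There are $k\ge1$ and $t_i\to\infty$ such that $(M,g(t_i))\to Y$ and the embeddings $\Phi_i:M\to\PP^N$ given by orthonormal bases of $H^0(M,-kK_M)$ at time $t_i$ have the following properties.
\begin{enumerate}
\item The Bergman functions lie between $c$ and $C$, and the sections have gradients bounded by $C$.
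\item The images $\Phi_i(M)$ converge in the Hilbert scheme to a normal variety $W$ with klt singularities.
\item The maps $\Phi_i$ converge to a homeomorphism $Y\to W$ that takes $Y\setminus S$ biholomorphically onto the smooth locus of $W$.
\end{enumerate}
\end{theorem}

\section{Ricci curvature along a K\"ahler-Ricci flow}

The form $\omega-\ric=d(d^cu)$ is exact, and it has a bounded primitive. We will show that it has a primitive of size almost $r$ at each scale $r$. The mechanism is the Bochner-Yano inequality for divergence free vector fields. An elliptic counterpart is the theorem of Conlon and Hein \cite{ch} and Chiu \cite{chiu} that subquadratic harmonic functions on Calabi-Yau manifolds of maximal volume growth are pluriharmonic.

Along a Ricci flow, consider the Hodge heat equation for $1$-forms,
\begin{equation}\label{hodge}
\partial_s\beta=-(dd^*+d^*d)\beta=\Delta\beta-\ric(\beta).
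\end{equation}
Its solutions satisfy $(\partial_s-\Delta)|\beta|^2=-2|\nabla\beta|^2$, so $|\beta|^2$ and $|\beta|$ are subsolutions of the heat equation. If $w$ solves the heat equation, then $dw$ solves (\ref{hodge}). The next proposition needs no curvature bound and no complex structure.

\begin{proposition}\label{prop-primitive}
Let $h(s)$, $s\in[-1,0]$, be a Ricci flow on a closed manifold, and let $\beta$ solve (\ref{hodge}). For every base point $x$ and every $\tau_0\in(0,1]$ there is a smooth function $w$ such that
$$\|\beta(-\tau_0)-dw\|_{L^2(\nu_{\tau_0})}\le\sqrt{3\tau_0}\;e^{3\sqrt{A\log(1/\tau_0)}}\,\|\beta(-1)\|_{L^2(\nu_1)}.$$
\end{proposition}

\begin{proof}
Write $\dv_fZ=\dv Z-\langle\nabla f,Z\rangle$. At time $-\tau_0$ choose $w$ so that the vector field $Z_0$ dual to $\beta-dw$ has $\dv_fZ_0=0$. For $\tau\in[\tau_0,1]$ solve
$$\partial_\tau Z=\Delta Z-2\nabla_{\nabla f}Z-\ric(Z),\qquad Z(\tau_0)=Z_0.$$
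This is the adjoint of (\ref{hodge}). Indeed, $\frac d{d\tau}\int\phi\,d\nu_\tau=\int(\partial_\tau\phi+\Delta\phi)\,d\nu_\tau$ for every function $\phi$, and integration by parts gives
\begin{equation}\label{pairing}
\frac d{d\tau}\int\alpha(Z)\,d\nu_\tau=0\quad\text{for every solution $\alpha$ of (\ref{hodge}).}
\end{equation}
Write $\|Z(\tau)\|_p$ for the norm in $L^p(\nu_\tau)$. From $\partial_\tau|Z|^2=\Delta|Z|^2-2\langle\nabla f,\nabla|Z|^2\rangle-2|\nabla Z|^2$ we also get
\begin{equation}\label{energy}
\frac d{d\tau}\|Z\|_2^2=-2\|\nabla Z\|_2^2.
\end{equation}

\begin{claim}\label{claim-dual}
We have $\dv_fZ=0$ for all $\tau$, and $\|Z(\tau)\|_4\le\|Z(\tau/3)\|_2$ for $\tau\ge3\tau_0$.
\end{claim}

\begin{proof}
Take any function $\phi$ at time $-\tau$ and evolve it by the heat equation. By (\ref{pairing}), $\int d\phi(Z)\,d\nu_\tau=\int d\phi(Z_0)\,d\nu_{\tau_0}=0$. This is the first assertion. Next take any $1$-form $\alpha$ at time $-\tau$ and evolve it by (\ref{hodge}). By (\ref{pairing}) and Theorem \ref{thm-hyper} applied to $|\alpha|$,
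$$\int\alpha(Z)\,d\nu_\tau=\int\alpha(Z)\,d\nu_{\tau/3}\le\|\alpha(-\tau)\|_{L^{4/3}(\nu_\tau)}\|Z(\tau/3)\|_2.$$
The second assertion follows by duality.
\end{proof}

Since $\dv_fZ=0$, commuting derivatives gives
$$\dv_f(\nabla_ZZ)=\nabla_iZ^j\,\nabla_jZ^i+(\ric+\nabla^2f)(Z,Z).$$
We integrate against $\nu_\tau$ and use $-\nabla_iZ^j\nabla_jZ^i\le|\nabla Z|^2$ to obtain
$$\|\nabla Z\|_2^2\ge\frac1{2\tau}\|Z\|_2^2+\int\mathcal T(Z,Z)\,d\nu_\tau.$$
Put $I(\tau)=\tau\|Z(\tau)\|_2^2$. For $\tau\le3\tau_0$, (\ref{energy}) gives $I(\tau)\le3I(\tau_0)$. For $\tau\ge3\tau_0$, (\ref{energy}), the last inequality and Claim \ref{claim-dual} give
$$I'(\tau)\le2\tau\,\eta(\tau)\|Z(\tau)\|_4^2\le6\,\eta(\tau)\,I(\tau/3).$$
Gronwall's inequality for $\sup_{[\tau_0,\tau]}I$ now yields
\begin{equation}\label{gronwall}
I(1)\le3I(\tau_0)\exp\Big(6\int_{\tau_0}^1\eta\,d\tau\Big).
\end{equation}
By (\ref{entropy}) and the Cauchy-Schwarz inequality, $\int_{\tau_0}^1\eta\,d\tau\le\sqrt{A\log(1/\tau_0)}$. Finally, (\ref{pairing}) gives
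$$\|Z_0\|_2^2=\int\beta(Z_0)\,d\nu_{\tau_0}=\int\beta(Z)\,d\nu_1\le\|\beta(-1)\|_{L^2(\nu_1)}\,I(1)^{1/2}.$$
Since $I(\tau_0)=\tau_0\|Z_0\|_2^2$, the proposition follows from (\ref{gronwall}).
\end{proof}

\begin{proposition}\label{prop-pointwise}
For $t\ge2$ put $\Lambda(t)=\sup_{M\times[t-2,t]}|\nabla u|$. Then
$$|\ric-g|(x,t)\le C\Lambda(t)\exp\Big(C\sqrt{\log(1/\rr(x,t))}\Big).$$
\end{proposition}

\begin{proof}
Let $r=\epsilon_0\rr(x,t)$, and take $t_0=t+\log(1+2r^2)$ in (\ref{h}) and (\ref{v}). Then $s=-r^2$ corresponds to the time $t$. The Hodge Laplacian commutes with the complex structure, so $\beta=d^cv$ solves (\ref{hodge}). We have $|\beta(-1)|\le C\Lambda(t)$, and $|d\beta|(x,-r^2)$ is a fixed multiple of $|\ric-g|(x,t)$.

Apply Proposition \ref{prop-primitive} with base point $x$ and $\tau_0=2r^2$. Evolve $w$ by the heat equation and put $\gamma=\beta-dw$. Then $\gamma$ solves (\ref{hodge}) and $d\gamma=d\beta$. Since $|\gamma|^2$ is a subsolution,
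$$\int|\gamma|^2d\nu_\tau\le r^2B^2\quad\text{for }\tau\le2r^2,\qquad\text{where } B=C\Lambda(t)\,e^{C\sqrt{\log(1/r)}}.$$
On $Q=B_{g(t)}(x,r)\times[-2r^2,-r^2]$, Theorem \ref{thm-bz} gives $|\rem|\le r^{-2}$ and $K(x,0;\cdot,\cdot)\ge cr^{-m}$. Hence
$$r^{-m-2}\iint_Q|\gamma|^2dV\,ds\le Cr^2B^2.$$
The region $Q$ is noncollapsed and has bounded curvature at scale $r$. The interior estimate for the linear system (\ref{hodge}) therefore gives $|\nabla\gamma|(x,-r^2)\le CB$, and so $|d\beta|(x,-r^2)\le CB$.
\end{proof}

We also need a standard bound on the curvature in terms of the potential.

\begin{lemma}\label{lem-curv}
If $L=1+\sup_{M\times[0,t]}|\varphi|$, then $|\rem|(\cdot,t)\le e^{CL}$.
\end{lemma}

\begin{proof}
The volume forms $e^{-u}\omega^n$ and $e^{-\varphi-u(0)}\omega_0^n$ have the same Ricci form, so they are proportional. Hence $|\log(\omega^n/\omega_0^n)|\le CL$ on $[0,t]$. The parabolic Schwarz lemma and the definition of $\varphi$ give
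$$(\partial_t-\tfrac12\Delta)\log\tr_\omega\omega_0\le C_0\tr_\omega\omega_0,\qquad(\partial_t-\tfrac12\Delta)\varphi=u-n+\tr_\omega\omega_0.$$
The maximum principle for $\log\tr_\omega\omega_0-(C_0+1)\varphi$ gives $\tr_\omega\omega_0\le e^{CL}$. Thus $e^{-CL}\omega_0\le\omega\le e^{CL}\omega_0$ on $[0,t]$. Sherman and Weinkove \cite{shw} proved that if $a^{-1}\omega_0\le\omega\le a\omega_0$ along a K\"ahler-Ricci flow on a unit time interval, then $|\rem|\le Ca^C$ at the end of that interval. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-ricci}]
Estimate (\ref{pointwise}) is Proposition \ref{prop-pointwise} together with $\Lambda\le C$. Splitting $M$ into the sets $\{e^{-j-1}<\rr\le e^{-j}\}$ and using Theorem \ref{thm-compact}, we get
$$\int_M|\ric|^pdV\le C^p\sum_{j\ge0}e^{Cp\sqrt{j+1}-3j}\le e^{C'p^2}.$$
Since $|\varphi|\le Ct$, Lemma \ref{lem-curv} gives $\rr\ge e^{-C(1+t)}$. Then (\ref{pointwise}) gives $|\ric|\le e^{C\sqrt{1+t}}$.

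For the flow (\ref{h}) we have $(\partial_s-\Delta)R=2|\ric|^2$. Let $q$ be the exponent conjugate to $2m$. By Theorem \ref{thm-bz} and the upper bound on volumes, $\|\nabla_xK(x,0;\cdot,-\tau)\|_{L^q}\le C\tau^{-3/4}$. Duhamel's formula gives
$$|\nabla R|(x,0)\le C+C\int_0^1\tau^{-3/4}\|\ric(h(-\tau))\|_{L^{4m}}^2\,d\tau\le C.\qedhere$$
\end{proof}

\begin{remark}\label{rem-open}
The only loss in (\ref{pointwise}) comes from the integral in (\ref{gronwall}). A bound $\int_0^1\eta\,d\tau\le C$, uniform in the base point and in $t_0$, would give $|\ric|\le C$ on every Fano manifold. We have only (\ref{entropy}).
\end{remark}

\section{Size of the singular set}

By Chern-Weil theory and the bound on $R$, we have $\int_M|\rem|^2dV\le C$ along the flow. We will show that a ball carrying little of this integral contains few points of high curvature. The Chern-Simons argument in Claim \ref{claim-cs} is that of Cheeger, Colding and Tian \cite{cct}.

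\begin{lemma}\label{lem-cover}
There is $\epsilon\in(0,\frac14)$ with the following property. Suppose $t\ge2$, $\rho\le\epsilon$ and $\int_{B(x,4\rho)}|\rem|^2\le\epsilon\rho^{m-4}$ at time $t$. Then $B(x,\rho)\cap\{\rr<\epsilon\rho\}$ is covered by a finite, possibly empty, family of balls whose radii satisfy
$$\epsilon\rho\le\rho_j\le\rho/4,\qquad\sum_j(2\rho_j)^{m-9/2}\le\rho^{m-9/2}.$$
\end{lemma}

\begin{proof}
Otherwise take counterexamples with $\epsilon_i\to0$, rescale them so that $\rho=1$, and pass to a limit $(X,x)$ by Theorem \ref{thm-compact}.

\begin{claim}\label{claim-cs}
A tangent cone at a point of $\bar B(x,1)$ that splits off $\R^{m-4}$ is Euclidean.
\end{claim}

\begin{proof}
By a diagonal argument the cone is itself a limit of rescaled time slices $(M,g_i,y_i)$, and $\int|\rem|^2\to0$ on every ball of fixed radius about $y_i$. So its regular part is flat and connected. Its singular set is invariant under translations and dilations and has dimension at most $m-4$. Therefore the cone is $\R^{m-4}\times(\R^4/\Gamma)$, where $\Gamma$ is finite and acts freely on $S^3$. Suppose $\Gamma$ is nontrivial. It commutes with the limit complex structure, so $\R^{m-4}$ is a complex subspace and $\Gamma\subset U(2)$.

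Let $z$ be the projection to $\R^{m-4}$, and let $b$ be the distance to the singular set. Approximate them uniformly by smooth, uniformly Lipschitz maps $z_i,b_i$ on $B(y_i,3)$. By patching, we may assume that $z_i=z$ and $b_i=b$ on $\{|z|\le1,\ \frac12\le b\le2\}$, under the diffeomorphisms that define the smooth convergence. For a regular value $\zeta$ of $z_i$ with $|\zeta|<\frac12$, the set $\Sigma=\{z_i=\zeta,\ b_i\le1\}$ is a compact oriented $4$-manifold with boundary $\{\zeta\}\times S^3/\Gamma$. By the coarea formula we can choose $\zeta=\zeta_i$ so that $\int_\Sigma|\rem|^2\to0$. Hence the integral over $\Sigma$ of the second Chern form of $g_i$ tends to $0$.

Modulo $\mathbb Z$, this integral is the Cheeger-Simons invariant $\hat c_2$ of $TM|_{\partial\Sigma}$. That invariant converges to the invariant of the flat bundle $\mathbb C^{n-2}\oplus(S^3\times\mathbb C^2)/\Gamma$. Computed with the radial unit section, the latter equals $\pm\vol(S^3/\Gamma)/\vol(S^3)=\pm1/|\Gamma|$. This is not an integer, a contradiction.
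\end{proof}

By the claim and Theorem \ref{thm-compact}, the compact set $S\cap\bar B(x,1)$ has dimension at most $m-5$, and it is empty if $m=4$. Cover it by finitely many open balls with radii $\rho_j\le1/4$ and $\sum(2\rho_j)^{m-9/2}\le1$. The convergence is smooth outside $S$. So for large $i$ the corresponding balls in $M$ cover $B(x_i,1)\cap\{\rr<\epsilon_i\}$, and $\rho_j\ge\epsilon_i$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-size}]
We may assume $t\ge2$ and $r\le\epsilon$. Let $U=\{\rr<r\}$. For $x\in U$ let $\rho(x)$ be the least $\rho\in\{r,2r,4r,\dots\}$ such that
$$\rho>\epsilon\qquad\text{or}\qquad\int_{B(x,4\rho)}|\rem|^2>\epsilon(\rho/2)^{m-4}.$$
Then Lemma \ref{lem-cover} applies to $B(x,\rho')$ whenever $r\le\rho'\le\rho(x)/2$. Put $U_\rho=\{x\in U:\rho(x)=\rho\}$. By the $L^2$ bound on $\rem$ and the bounds on volumes, $U_\rho$ is covered by at most $C\rho^{4-m}$ balls of radius $\rho/2$ centred in $U_\rho$.

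If a ball of this cover has radius at least $r/\epsilon$, replace it by the balls of Lemma \ref{lem-cover}. Discard those that miss $U_\rho$, and recentre the others in $U_\rho$, doubling their radii. This does not increase the sum of the $(m-\frac92)$-th powers of the radii, and each new radius is at most half the old one. After finitely many steps all radii $\rho_j$ are less than $r/\epsilon$, and $\sum\rho_j^{m-9/2}\le C\rho^{-1/2}$. Therefore
$$\vol(U_\rho)\le C\sum\rho_j^m\le Cr^{9/2}\rho^{-1/2}.$$
Summing over $\rho=2^jr$ gives $\vol(U)\le Cr^4$.

The function $\rr(\cdot,t_i)$ is $1$-Lipschitz and tends to $0$ along points converging to $S$. So the estimate passes to the $r$-neighbourhood of $S$ in $Y$. The $L^p$ bounds on $\ric(\bar g)$ follow from Theorem \ref{thm-ricci} and Fatou's lemma.
\end{proof}

\section{K\"ahler-Einstein metric as a limit}

Assume now that $M$ is K-semistable. In view of Proposition \ref{prop-pointwise}, we want to show that $u$ decays like a power of $t$ while the curvature grows at most like a power of $t$.

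Let $\mathcal H$ be the space of smooth K\"ahler potentials for $\omega_0$. For $\phi\in\mathcal H$ put $\MA(\phi)=(\omega_0+dd^c\phi)^n/V$, and let $\lambda_\phi$ be the probability volume form with Ricci form $\omega_0+dd^c\phi$. The Ding functional $D$ is defined, up to a constant, by $dD_\phi=\lambda_\phi-\MA(\phi)$. It is bounded below by a theorem of Li \cite{li}, and we normalize it by $\inf D=0$.

Along the flow $\lambda_\varphi=e^{-u}\MA(\varphi)$. Put $a(t)=\|u\|_{L^2(\MA(\varphi))}$. Since $u$ is bounded,
\begin{equation}\label{ding}
\frac d{dt}D(\varphi)=-\int_Mu(1-e^{-u})\,\MA(\varphi)\le-c\,a(t)^2.
\end{equation}
The quantity $-\int ue^{-u}\MA(\varphi)$ is comparable to $a^2$. It is nonincreasing \cite{pali}, as a consequence of Futaki's Poincar\'e inequality
\begin{equation}\label{poincare}
\int\Big(w-\int w\,d\lambda_\varphi\Big)^2d\lambda_\varphi\le\int|\bar\partial w|^2d\lambda_\varphi.
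\end{equation}
Hence $a(t')\le Ca(t)$ for $t'\ge t$. Theorem \ref{thm-bz} applied to (\ref{v}) gives $|\nabla u|(\cdot,t+1)\le Ca(t)$ for $t\ge1$. As $u$ vanishes somewhere and the diameter is bounded,
\begin{equation}\label{c1}
\|u(t+1)\|_{C^1}\le Ca(t),\qquad\int_0^\infty\|u\|_{L^\infty}^2dt\le C.
\end{equation}
In particular $u\to0$ in $C^1$, and the limit $Y$ of Theorem \ref{thm-alg} is K\"ahler-Einstein. We first transplant its metric back to $M$.

\begin{proposition}\label{prop-approx}
For every $\ell\ge1$ there is $\psi_\ell\in\mathcal H$ such that $|\psi_\ell|\le C\ell$ and the total variation of $\lambda_{\psi_\ell}-\MA(\psi_\ell)$ is at most $Ce^{-\ell}$.
\end{proposition}

\begin{proof}
Identify $Y$ with $W$, and let $\theta=\frac1k\omega_{FS}$. By Theorem \ref{thm-alg}, the K\"ahler-Einstein form on $W\setminus S$ is $\omega_W=\theta+dd^c\psi$, where
\begin{equation}\label{W}
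|\psi|+|\nabla\psi|_{\omega_W}\le C,\qquad\theta\le C\omega_W,\qquad\int_{W\setminus S}\omega_W^n=V.
\end{equation}
Since $u\to0$, (\ref{poincare}) passes to the limit. It gives a Poincar\'e inequality for $\omega_W$, valid for Lipschitz functions with compact support in $W\setminus S$.

The point $[W]$ of the Hilbert scheme lies in the closure of the $GL(N+1)$-orbit of $[\Phi_1(M)]$. So there is a flat family $\mathcal X\subset\PP^N\times\mathcal C$ over a smooth algebraic curve, with an algebraic local coordinate $\sigma$, whose fibres are $X_0=W$ and $X_\sigma=P(\sigma)\Phi_1(M)$ for $\sigma\ne0$. Here $P$ is a rational map from $\mathcal C$ to $GL(N+1)$. We restrict the family to a small disc about $0$. The space $\mathcal X$ is normal, and $\sigma$ is a submersion outside $S\subset X_0$.

The isomorphism $\mathcal O(1)\cong-kK_{\mathcal X/\mathcal C}$ over $\sigma\ne0$ has a zero or pole of some order along the prime divisor $W=\{\sigma=0\}$. After multiplication by a power of $\sigma$ it extends to an isomorphism on $\mathcal X$. The Fubini-Study metric then defines fibrewise volume forms $\Omega_\sigma=F\theta^n$ with Ricci form $\theta$. The function $F$ is positive, smooth and semialgebraic on $\mathcal X\setminus S$. The function $\psi+\log(\omega_W^n/\Omega_0)$ is pluriharmonic on $W\setminus S$, hence constant by normality. We normalize $\psi$ so that
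$$\omega_W^n=e^{-\psi}\Omega_0.$$
Let $d_S$ be the distance to $S$ in the product metric of $\PP^N\times\mathcal C$, with $d_S=1$ if $S$ is empty. For small $\rho>0$ put $W_\rho=W\cap\{d_S>\rho\}$. In this proof the exponent $c>0$ may decrease from line to line.

\begin{claim}\label{claim-int}
We have $\int_{X_\sigma}d_S^{-c}\,\Omega_\sigma\le C$ for all small $\sigma$, including $\sigma=0$.
\end{claim}

\begin{proof}
This is the local computation used in \cite{dgg}. By inversion of adjunction $(\mathcal X,W)$ is plt. Take a log resolution of this pair and of the ideal of $S$ that is an isomorphism outside $S$. Near a point over $\sigma=0$ there are coordinates $z_0,\dots,z_n$ in which $\sigma=\prod z_j^{m_j}$ and $m_0>0$. If the strict transform of $W$ meets the chart, we take it to be $\{z_0=0\}$. In these coordinates
$$\Omega_\sigma\le C|z_0|^{2a_0}\prod_{j\ge1}|z_j|^{2a_j-2}\sqrt{-1}\,dz_j\wedge d\bar z_j,\qquad d_S\ge c\prod_{j\ge0}|z_j|^{b_j}.$$
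Here the $a_j$ are log discrepancies. They are positive, except that $a_0=b_0=0$ for the strict transform of $W$. Each fibre covers the $(z_1,\dots,z_n)$-polydisc at most $m_0$ times, and the claim follows.
\end{proof}

\begin{claim}\label{claim-transport}
There is $b>0$ such that for small $\rho$ and $\sigma=\rho^b$ there is a smooth embedding $G:W_{\rho/2}\to X_\sigma$ with $X_\sigma\setminus G(W_\rho)\subset\{d_S\le2\rho\}$ and
$$|G^*J-J|_{\omega_W}+|G^*\theta-\theta|_{\omega_W}+|G^*\Omega_\sigma/\Omega_0-1|\le\rho.$$
\end{claim}

\begin{proof}
Let $\xi$ be the lift of $\partial/\partial\,\mathrm{Re}\,\sigma$ to $\mathcal X\setminus S$ that is orthogonal to the fibres. The functions $|\xi|$, $|\nabla\xi|$, $F$ and $|\nabla\log F|$ are continuous and semialgebraic on $\mathcal X\setminus S$. By the \L ojasiewicz inequality they are at most $Cd_S^{-b'}$ for some $b'$. By (\ref{W}) and the equation for $\omega_W^n$, we also have $c\theta\le\omega_W\le Cd_S^{-b'}\theta$.

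Let $G$ be the flow of $\xi$ for time $\sigma$. It moves the points of $W_{\rho/2}$ by at most $C\rho^{b-b'}$. Its differential differs from parallel transport by at most $C\rho^{b-b'}$, and parallel transport preserves the complex structure and the K\"ahler form of $\mathcal X\setminus S$. This gives the estimates when $b$ is large. The inclusion follows by running the flow backwards.
\end{proof}

\begin{claim}\label{claim-cutoff}
There is a Lipschitz function $0\le\chi\le1$, with compact support in $W_\rho$, such that $\int_W(|\nabla\chi|^2+1-\chi)\,\omega_W^n\le C\rho^c$.
\end{claim}

\begin{proof}
We may assume $S\ne\emptyset$. By \cite[Theorem 2]{gkss}, if the central fibre of a projective $\mathbb Q$-Gorenstein smoothing is a klt K\"ahler-Einstein variety, then its K\"ahler-Einstein potential is H\"older continuous for the distance of $\PP^N$. This applies to $\psi$.

We turn this into a distance estimate as in \cite{yli}; see also \cite{gss}. Let $\pi:\tilde W\to W$ be a resolution that is an isomorphism outside $S$, and put $\delta=\dist_Y(\pi(\cdot),S)$. This function is continuous. In a coordinate chart of $\tilde W$, its Euclidean gradient satisfies $|\nabla\delta|^2\le C\,\tr(\pi^*\omega_W)$ outside $\pi^{-1}(S)$. Integration by parts and the H\"older bound on $\psi$ show that the integral of this trace over a coordinate ball of radius $r$ is at most $Cr^{m-2+c}$. The set $\pi^{-1}(S)$ has zero capacity, so $\delta\in W^{1,2}$, and $\delta$ is H\"older continuous on $\tilde W$ by Morrey's lemma. It vanishes on $\pi^{-1}(S)$. The \L ojasiewicz inequality now gives $\dist_Y(\cdot,S)\le C_1d_S^{\,c}$ on $W$.

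Put $r=C_1\rho^c$. Let $\chi$ be the piecewise linear function of $\dist_Y(\cdot,S)$ that is $0$ below $2r$ and $1$ above $3r$. By Theorem \ref{thm-size} the integral in the claim is at most $Cr^2$.
\end{proof}

Choose a smooth function $\tilde\psi$ on $X_\sigma$ with $|\tilde\psi|\le C$ and $\tilde\psi\circ G=\psi$ on $W_\rho$. By Claims \ref{claim-int} and \ref{claim-transport},
\begin{equation}\label{tails}
\Omega_\sigma(X_\sigma\setminus G(W_\rho))+\Omega_0(W\setminus W_\rho)\le C\rho^c.
\end{equation}
Hence $\kappa=V/\int e^{-\tilde\psi}\Omega_\sigma$ satisfies $|\kappa-1|\le C\rho^c$. By Yau's theorem there is a smooth $\phi$ on $X_\sigma$ with
$$(\theta+dd^c\phi)^n=\kappa\,e^{-\tilde\psi}\Omega_\sigma,\qquad\theta+dd^c\phi>0.$$
By Claim \ref{claim-int} and the bound $F\le Cd_S^{-b'}$, the density of the right side with respect to $\theta^n$ is uniformly bounded in $L^p(\theta^n)$ for some $p>1$. In a projective family with reduced irreducible fibres, such a bound implies a uniform bound on the oscillation of $\phi$ \cite[Theorem A and sections 2, 3]{dgg}. So we may assume that $|\phi|\le C$ and that $w=\phi\circ G-\psi$ satisfies $0\le w\le C$ on $W_\rho$.

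We show that $w$ is almost constant, measuring norms with $\omega_W$. The form $\Theta=G^*(\theta+dd^c\phi)$ is positive for $G^*J$, and $\Theta^n\ge(1-C\rho^c)\omega_W^n$. The $G^*J$-invariant part $\omega'$ of $\omega_W$ is within $C\rho$ of $\omega_W$. By positivity of $\Theta$ and the arithmetic-geometric mean inequality,
$$\Theta\wedge\omega_W^{n-1}\ge(1-C\rho)\,\Theta\wedge\omega'^{\,n-1}\ge(1-C\rho^c)\,\omega_W^n.$$
Put $\alpha=G^*d^c\phi-d^c\psi$. Then $d\alpha=\Theta-\omega_W-(G^*\theta-\theta)$, so Claim \ref{claim-transport} and (\ref{W}) give
$$d\alpha\wedge\omega_W^{n-1}\ge-C\rho^c\omega_W^n,\qquad|\alpha-d^cw|\le C\rho\,(|\nabla w|+1).$$
Multiply the first inequality by $\chi^2w$ and apply Stokes' theorem to get
$$\int d(\chi^2w)\wedge\alpha\wedge\omega_W^{n-1}\le C\rho^c.$$
Now $dw\wedge d^cw\wedge\omega_W^{n-1}=\frac1{2n}|\nabla w|^2\omega_W^n$. Absorbing the error terms, we obtain
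$$\int\chi^2|\nabla w|^2\omega_W^n\le C\int|\nabla\chi|^2\omega_W^n+C\rho^c\le C\rho^c.$$
The Poincar\'e inequality for $\chi w$, Claim \ref{claim-cutoff} and (\ref{tails}) give a bounded constant $w_0$ with
$$\int_{X_\sigma}|\phi-\tilde\psi-w_0|\,\Omega_\sigma\le C\rho^c.$$
Since $\phi$ and $\tilde\psi$ are bounded, the probability measures proportional to $e^{-\phi}\Omega_\sigma$ and $e^{-\tilde\psi}\Omega_\sigma$ differ by at most $C\rho^c$ in total variation. The first has Ricci form $\theta+dd^c\phi$. The second is $(\theta+dd^c\phi)^n/V$.

Finally, pull back to $M$ by $P(\sigma)\Phi_1$. The norms of $P(\sigma)^{\pm1}$ are at most $\sigma^{-C}$. So the pullback of $\theta+dd^c\phi$ has a potential in $\mathcal H$ bounded by $C\log(1/\rho)$. Choosing $\rho^c=e^{-\ell}$ proves the proposition for large $\ell$. For bounded $\ell$ take $\psi_\ell=0$.
\end{proof}

We compare the flow with $\psi_\ell$ in the Mabuchi distance $d_2$, by the variational inequality familiar from gradient flows of convex functionals. We use three facts.
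\begin{enumerate}
\item (Chen \cite{chen}) Potentials $\phi_0,\phi_1\in\mathcal H$ are joined by a weak geodesic $\gamma$ with bounded Laplacian. It satisfies $|\dot\gamma|\le\sup|\phi_1-\phi_0|$ and $d_2(\phi_0,\phi_1)^2=\int\dot\gamma(1)^2\MA(\phi_1)$. The derivative of $\frac12d_2(\phi_0,\cdot)^2$ at $\phi_1$ in a direction $w$ is $\int w\,\dot\gamma(1)\,\MA(\phi_1)$.
\item (Berndtsson \cite{bern}) $D$ is convex along $\gamma$.
\item (Darvas \cite{darvas}) $\|\phi\|_{L^2(\MA(0))}+\|\phi\|_{L^2(\MA(\phi))}\le Cd_2(0,\phi)$.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm-semistable}]
By convexity and Proposition \ref{prop-approx}, every $\phi\in\mathcal H$ satisfies
$$D(\psi_\ell)\le D(\phi)+Ce^{-\ell}\big(\ell+\sup|\phi|\big).$$
Letting $\ell\to\infty$ with $\phi$ fixed shows that $D(\psi_\ell)\to0$. Taking $\phi=\psi_{\ell+1}$ and summing over $\ell,\ell+1,\dots$ then shows that $D(\psi_\ell)\le C\ell e^{-\ell}$.

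Fix a large $T$. Put $\ell=\log T$ and $y(t)=d_2(\psi_\ell,\varphi(t))$, and let $\gamma$ be the geodesic from $\psi_\ell$ to $\varphi(t)$. Convexity gives
$$\int(1-e^{-u})\,\dot\gamma(1)\,\MA(\varphi)\le D(\psi_\ell)-D(\varphi).$$
Since $\dot\varphi=u=1-e^{-u}+O(u^2)$, we get
$$\frac12\frac d{dt}y^2+D(\varphi)\le\frac{C\ell}T+C\|u\|_{L^\infty}^2\,y.$$
We integrate, using $y(0)\le C\ell$ and (\ref{c1}). With $y^*=\sup_{[0,T]}y$, the result is
$$\frac12y(t)^2+\int_0^tD(\varphi)\le C\ell^2+Cy^*\qquad\text{for }t\le T.$$
Hence $y^*\le C\ell$ and $\int_0^TD(\varphi)\le C\ell^2$. As $D(\varphi)$ is nonincreasing, $D(\varphi(T/2))\le C\ell^2/T$. By (\ref{ding}), $\int_{T/2}^Ta^2\le C\ell^2/T$, and therefore $a(T)\le C\log T/T$. This holds for all large $T$, so (\ref{c1}) gives
\begin{equation}\label{decay}
\Lambda(T)\le\frac{C\log T}T.
\end{equation}

For $t\le T$ we have $d_2(0,\varphi(t))\le y(0)+y(t)\le C\log T$. Moreover $\Delta_{g(0)}\varphi\ge-2n$ and $\Delta_{g(t)}(-\varphi)\ge-2n$. Moser iteration with the uniform Sobolev constant, followed by Darvas' inequality, gives
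$$\sup_M|\varphi(t)|\le C\big(1+\|\varphi\|_{L^2(\MA(0))}+\|\varphi\|_{L^2(\MA(\varphi))}\big)\le C\log T.$$
By Lemma \ref{lem-curv}, $|\rem|(\cdot,T)\le T^C$, and so $\rr(\cdot,T)\ge T^{-C}$. Inserting this and (\ref{decay}) into Proposition \ref{prop-pointwise}, we obtain
$$\sup_M|\ric-g|(\cdot,T)\le\frac{C\log T}T\exp\big(C\sqrt{\log T}\big).$$
The factor $\log T$ is absorbed by increasing $C$.
\end{proof}

\end{document}
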